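\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Division by smooth functions]{Division of distributions by smooth functions: a necessary and sufficient condition and sharp weighted estimates}
\author{Claude}
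\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the smooth functions on an open subset of $\bR^d$ by which every distribution can be divided. This answers the division problem of Schwartz for $C^\infty$ divisors. The condition is that the zeros have finite order and that the local factors of the function satisfy the \L ojasiewicz inequality uniformly. We also show that every nontrivial real solution of a second-order elliptic equation with smooth coefficients is such a divisor and generates the ideal of its zero set. For these solutions we obtain weighted Sobolev estimates of the quotient with the optimal loss of derivatives.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\bR^d$ be open, let $u\in C^\infty(\Omega)$ be complex-valued, and denote its zero set by $Z(u)$. The division problem of Schwartz \cite{Sch} asks when the equation $uT=S$ has a solution $T\in\cD'(\Omega)$ for every distribution $S$. For $d=1$ he showed that this happens exactly when all zeros of $u$ have finite order. The following theorem gives the answer in every dimension. Here $\|f\|_{C^m(E)}=\max_{|\gamma|\le m}\sup_E|D^\gamma f|$.

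\begin{theorem}\label{thm0}
For $u\in C^\infty(\Omega)$, the following conditions are equivalent.

\textup{(i)} Every $S\in\cD'(\Omega)$ has the form $uT$ with $T\in\cD'(\Omega)$.

\textup{(ii)} Every $S\in L_1(\Omega)$ has the form $uT$ with $T\in\cD'(\Omega)$.

\textup{(iii)} The set $Z(u)$ has empty interior and the ideal $uC^\infty(\Omega)$ is closed in $C^\infty(\Omega)$.

\textup{(iv)} All zeros of $u$ have finite order, and for each compact $E\subset\Omega$ there is an integer $m\ge1$ with the following property. Let $x\in E$, $0<r<1/m$, and $B=B_r(x)\subset\Omega$. If
\begin{equation}\label{factor}
u=fg\ \text{ in }B,\qquad \|f\|_{C^m(B)},\ \|g\|_{C^m(B)}\le 1/r,\qquad Z(g)\cap B=\emptyset
\end{equation}
for some complex-valued $f,g\in C^\infty(B)$, then $|g(x)|\ge r^m$.
\end{theorem}

For the trivial factorization $f=1$, $g=u$, condition (iv) gives the \L ojasiewicz inequality: for each compact $E\subset\Omega$ there is $M>0$ such that
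\begin{equation}\label{Loj}
|u(x)|\ge M^{-1}\min\{1,\dist(x,Z(u))\}^M,\quad x\in E.
\end{equation}
This inequality has long been known to be necessary for division but not sufficient \cite{Mal,Tou}. For example,
\begin{equation}\label{exple}
u=x_1\big(x_1^2+e^{-1/x_2^2}\big)
\end{equation}
satisfies \eqref{Loj} and generates an ideal which is not closed. The second factor in \eqref{exple} violates \eqref{Loj}. Theorem \ref{thm0} says that, for functions with zeros of finite order, a factor of this kind is the only obstruction, provided that we admit factors defined on small balls.

H\"ormander \cite{Hor} proved that division is possible when $u$ is a nonzero polynomial, and \L ojasiewicz \cite{Loj} proved it for real analytic $u$. H\"ormander's argument rests on the inequality \eqref{Loj} for each of the functions
\begin{equation}\label{Fl}
F_l(x)=\sum_{|\gamma|<l}|D^\gamma u(x)|,\quad l=1,2,\ldots.
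\end{equation}
Whitney \cite{Whi} described the closure of an ideal, and the theory of closed ideals was developed by Malgrange and Tougeron; see the books \cite{Mal,Tou} and the survey \cite{Mal03}. Further sufficient conditions are known for generic smooth functions \cite{Tou}, quasianalytic functions \cite{BM}, and hyperbolic polynomials with smooth coefficients \cite{CC}. The problem for tempered distributions of one variable was solved in \cite{BFJ}. As far as we know, in general dimension no necessary and sufficient condition was available, apart from functional analytic and homological reformulations. In Corollary \ref{cor1} we recover H\"ormander's condition. We also show there that \eqref{Loj} alone is sufficient for real functions with zeros of order at most two. By \eqref{exple}, this is false for order three.

Our second result concerns real solutions of second-order elliptic equations with smooth coefficients. These need not satisfy H\"ormander's condition. If $\phi$ is smooth and $|\phi''|\le1$, then
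\begin{equation}\label{exple2}
u=x_1x_2+\phi(x_3)\quad\text{solves}\quad \Delta u-\phi''(x_3)D_{12}u=0.
\end{equation}
The set $\{u=|Du|=0\}$ can be any closed subset of a line, and $F_2$ violates \eqref{Loj} when $\phi=ce^{-1/x_3^2}$. Nevertheless, we show in Theorem \ref{thm-ell} that if $u$ is a real solution with zeros of order at most $n$, then
$$
\|h/u\|_{W^k_p(B_1,\omega)}\le N\|h\|_{W^{k+n}_p(B_2,\omega)}
$$
for every $h$ vanishing on $Z(u)$ and every Muckenhoupt weight $\omega\in A_p$. The loss of $n$ derivatives is optimal.

Quotients $h/u$ have been studied extensively when $h$ is itself a solution. Logunov and Malinnikova \cite{LM1,LM2} proved analyticity when the coefficients are analytic. For Lipschitz coefficients, H\"older estimates were obtained in \cite{LL,TTV1}, and $C^{1,\alpha}$ estimates in the plane and for product structures in \cite{TTV2,Fio}. The closest work is that of Vita \cite{Vit}, who obtains Schauder estimates for ratios of solutions through a normalized polynomial approximation error. The quantity in Lemma \ref{osc} is of the same kind. In the present paper the numerator satisfies no equation, as the division problem requires.

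Our treatment of solutions of elliptic equations draws on Dong and Phan \cite{DP}. They treat the Dirichlet problem for operators such as $\Delta+\alpha x_d^{-1}D_d$, for which $x_d^{1-\alpha}$ is a solution vanishing on the boundary. For frozen coefficients they show that the quotient of a solution by $x_d^{1-\alpha}$ is regular. They reach general coefficients by estimating mean oscillations at each scale with respect to an underlying measure which is a power of $x_d$. We replace $x_d^{1-\alpha}$ by $u$ and the frozen problem by the Taylor expansion of $u$, and we measure $w=h/u$ with respect to $d\mu=|u|\,dx$. The average of $|w|$ on a ball is then the ratio of the averages of $|h|$ and $|u|$, which is stable under perturbations of both.

For solutions of elliptic equations this gives a mean oscillation estimate of the same form as in \cite{DP}. For a general $u$ we work with asymptotic numbers, so that the Taylor series of $u$ becomes an analytic function over Robinson's non-Archimedean field \cite{Rob}, where unique factorization is available. The passage between scales is an induction on the order of vanishing, as in \cite{Hor}.

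Section \ref{sec2} fixes the notation and states the main estimates. Section \ref{sec3} collects facts on harmonic polynomials and Tate algebras. In Section \ref{sec4} we treat solutions of elliptic equations. Section \ref{sec5} treats general divisors and contains the proofs of Theorem \ref{thm0} and the corollaries.

\section{Function spaces, notation, and main results}\label{sec2}

\subsection{Function spaces and notation}
We write $B_r=B_r(0)$ and use $\fint$ for averages. The order of $u$ at $x$ is the least $|\gamma|$ with $D^\gamma u(x)\ne0$. When a point is fixed, $f^{[i]}$ is the homogeneous part of degree $i$ in the Taylor expansion of $f$ there. The space of real polynomials of degree at most $k$ is $\cP_k$. For real or complex polynomials of bounded degree all norms are equivalent, and by compactness
\begin{equation}\label{prod}
N^{-1}\|P_1\|\,\|P_2\|\le\|P_1P_2\|\le N\|P_1\|\,\|P_2\|.
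\end{equation}

The centered Hardy--Littlewood maximal operator is denoted by $\cM$. The space $W^k_p(B,\omega)$ consists of the functions whose weak derivatives of order at most $k$ belong to $L_p(B,\omega\,dx)$.

Let $u$ be real and continuous. We say that a real $h\in W^1_1(B)$ \emph{vanishes on $Z(u)$} if
\begin{equation}\label{vanish}
D\big(h\mathbf 1_{\{u>0\}}\big)=\mathbf 1_{\{u>0\}}Dh\quad\text{in }\cD'(B).
\end{equation}
This condition is linear in $h$. It holds if $h$ is continuous and equal to zero on $Z(u)$. Indeed, $h$ is then the limit in $W^1_1(B)$ of the functions $(|h|-\ep)^+\operatorname{sign}h$, which are zero near $Z(u)$.

\subsection{Main results}
The hard implications in Theorem \ref{thm0} follow from an a priori estimate.

\begin{theorem}\label{thm-gen}
Let $u$ satisfy condition \textup{(iv)} of Theorem \ref{thm0}. Let $E\subset\Omega$ be compact, $E'\subset\Omega$ a compact neighborhood of $E$, and $k\ge0$. Then there exist $m$ and $N$ such that
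\begin{equation}\label{apriori}
\|w\|_{C^k(E)}\le N\|uw\|_{C^m(E')}\quad\text{for all }w\in C^\infty(\Omega).
\end{equation}
\end{theorem}

\begin{corollary}\label{cor1}
The conditions of Theorem \ref{thm0} hold in each of the following cases.

\textup{(a)} The zeros of $u$ have finite order, and each $F_l$ in \eqref{Fl} satisfies the \L ojasiewicz inequality.

\textup{(b)} The function $u$ is real, its zeros have order at most two, and it satisfies \eqref{Loj}.
\end{corollary}

For instance, (b) applies to $x_1^2+x_2^2-\phi(x_3)$ for every smooth $\phi\ge0$.

For the second theorem, let $a=(a_{ij})$ be a real symmetric matrix on $B_2$ with modulus of continuity $\varrho$ and eigenvalues in $[\nu,\nu^{-1}]$, where $\nu\in(0,1]$. Let $n\ge1$, $k\ge0$, and $m=k+n$. We assume that $u\in C^{m+1}(B_2)$ is real and that, for some $K\geq 1$,
\begin{equation}\label{ass}
|a_{ij}D_{ij}u|\le K(|Du|+|u|),\qquad F_{n+1}\ge K^{-1}\ \text{ in }B_2,\qquad\|u\|_{C^{m+1}(B_2)}\le K.
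\end{equation}

\begin{theorem}\label{thm-ell}
Assume \eqref{ass}. Let $h\in W^m_1(B_2)$ vanish on $Z(u)$, set $H=\mathbf 1_{B_2}\sum_{|\gamma|\le m}|D^\gamma h|$, and suppose that $\cM H\in L_1(B_2)$. Then $w=h/u$ belongs to $W^k_1(B_1)$ and
\begin{equation}\label{ptwise}
|D^\gamma w|\le N\cM H\quad\text{a.e. in }B_1,\quad|\gamma|\le k,
\end{equation}
where $N=N(d,\nu,\varrho,K,n,k)$. Consequently, if $p\in(1,\infty)$ and $\omega\in A_p(\bR^d)$, or if $p=\infty$ and $\omega=1$, then every $h\in W^{k+n}_p(B_2,\omega)$ vanishing on $Z(u)$ satisfies
\begin{equation}\label{weighted}
\|h/u\|_{W^k_p(B_1,\omega)}\le N\|h\|_{W^{k+n}_p(B_2,\omega)},
\end{equation}
where $N$ also depends on $p$ and $[\omega]_{A_p}$.
\end{theorem}

\begin{corollary}\label{cor2}
Let $\Omega$ be connected, and let $u\not\equiv0$ be a real solution of an elliptic equation $a_{ij}D_{ij}u+b_iD_iu+cu=0$ with real $C^\infty$ coefficients. Then
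$$
uC^\infty(\Omega)=\{h\in C^\infty(\Omega):h=0\text{ on }Z(u)\},
$$
and every distribution can be divided by $u$. If the zeros of $u$ have order at most $n$, then every distribution of order $k$ has the form $uT$ with $T$ of order at most $k+n$.
\end{corollary}

\begin{remark}
The loss in \eqref{weighted} cannot be reduced. Suppose that $u$ has order $n$ at the origin, and let $w_r=r^{k-d/p}\chi(\cdot/r)$ with $0\neq\chi\in C_0^\infty(B_1)$. As $r\to0$, the norm $\|w_r\|_{W^k_p}$ stays bounded below, whereas $\|uw_r\|_{W^{k+n-1}_p}\le Nr$.
\end{remark}

\begin{remark}
The continuity of $a$ cannot be dropped in Theorem \ref{thm-ell}. In the plane, let $h=\operatorname{Re}(x_1+ix_2)^3$ and $u=|x|^2h$. Then $(5\delta_{ij}-4x_ix_j/|x|^2)D_{ij}u=0$ and $Z(u)=Z(h)$, but $h/u$ is unbounded. The order of the equation also matters. With $\phi(s)=e^{-1/s^2}$, the function $u=x_1^2+\phi(x_2)$ solves $\Delta^2u-\frac12\phi^{(4)}(x_2)D_{11}u=0$ and violates \eqref{Loj}.
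\end{remark}

\section{Preliminaries on harmonic polynomials and Tate algebras}\label{sec3}

\subsection{Division by harmonic polynomials}
In this subsection $\|P\|=\fint_{B_1}|P|\,dx$. Let $\cH_n$ be the set of $P\in\cP_n$ with $\|P\|=1$ which solve $\bar a_{ij}D_{ij}P=0$ for some constant symmetric matrix $\bar a$ with eigenvalues in $[\nu,\nu^{-1}]$. This set is compact. The next lemma goes back to Brelot and Choquet \cite{BC} and Murdoch \cite{Mur}; see also \cite{LM1}.

\begin{lemma}\label{sign}
Let $P\in\cH_n$ and $P=P_1P_2$ with real polynomials $P_1,P_2$. Then $P_1$ takes both signs in every neighborhood of each of its real zeros.
\end{lemma}

\begin{proof}
After an affine change of variables, $P$ is harmonic and the zero is the origin. Denote the lowest homogeneous parts by a tilde. Then $\tilde P=\tilde P_1\tilde P_2$ is a homogeneous harmonic polynomial of degree greater than $\deg\tilde P_2$. It is therefore orthogonal to $\tilde P_2$ on $\partial B_1$, that is, $\int_{\partial B_1}\tilde P_1\tilde P_2^2=0$. Hence $\tilde P_1$ takes both signs, and so does $P_1$ near the origin.
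\end{proof}

\begin{lemma}\label{polydiv}
Let $P\in\cH_n$, and let $q\in\cP_m$ be zero on $Z(P)\cap B_1$. Then $q=\psi P$ in $B_1$ with $\psi$ smooth, and
$$
\|\psi\|_{C^{k+1}(B_{1/2})}\le N(d,\nu,n,m,k)\|q\|.
$$
\end{lemma}

\begin{proof}
Let $P_0$ be an irreducible factor of $P$ with a zero in $B_1$. It is a simple factor, because $P_0^2$ does not change sign. By Lemma \ref{sign}, we can choose coordinates so that for all $x'$ in an open set, $P_0(x',\cdot)$ changes sign on a segment in $B_1$. If $P_0$ did not divide $q$, Gauss's lemma would give polynomials $A_1,A_2$ such that $A_1P_0+A_2q$ is a nonzero polynomial in $x'$ alone. This polynomial would vanish on an open set. Thus $P_0$ divides $q$.

It follows that $P=P_1P_2$ and $q=P_1q_1$, where $P_2$ has no zero in $B_1$ and $\|P_2\|=1$. By \eqref{prod}, $\|P_1\|\le N$ and $\|q_1\|\le N\|q\|$. We claim that $|P_2|\ge1/N$ in $B_{1/2}$. Otherwise a limit of such factorizations gives an element of $\cH_n$ with a factor which vanishes somewhere in $\overline{B_{1/2}}$ and does not change sign in $B_1$. This contradicts Lemma \ref{sign}. Now take $\psi=q_1/P_2$.
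\end{proof}

\subsection{Asymptotic numbers and Tate algebras}\label{sec-tate}
Fix a nonprincipal ultrafilter on $\mathbb N$. Here and in Section \ref{sec5}, limits in $j$ are taken along this ultrafilter. Statements about sequences are meant for \emph{almost all} $j$, that is, for all $j$ in a member of the ultrafilter.

A \emph{scale} is a sequence $\rho=(\rho_j)$ of positive numbers with limit zero. For a complex sequence $c=(c_j)$, set
$$
v(c)=v_\rho(c)=\lim_j\frac{\log|c_j|}{\log\rho_j}\in[-\infty,\infty].
$$
The sequence is \emph{$\rho$-moderate} if $v(c)>-\infty$ and \emph{$\rho$-negligible} if $v(c)=\infty$. The moderate sequences modulo the negligible ones form a field $\bK=\bK_\rho$ with valuation $v$, which was introduced by Robinson \cite{Rob}. We write $[c_j]$ for the class of $c$. Nonzero constant sequences have valuation zero.

The field $\bK$ is complete. Indeed, if $v(c^{(i)})>i$ for $i\ge1$, we can choose representatives with $|c^{(i)}_j|\le\rho_j^i$ for all $j$, and then $[\sum_ic^{(i)}_j]$ is the sum of the series $\sum_ic^{(i)}$.

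For $\ep>0$, let $\cT_\ep$ be the ring of power series $f=\sum f_\gamma X^\gamma\in\bK[[X_1,\ldots,X_d]]$ with $v(f_\gamma)+\ep|\gamma|\to\infty$ as $|\gamma|\to\infty$. Set
$$
V_\ep(f)=\min_\gamma\big(v(f_\gamma)+\ep|\gamma|\big).
$$
Such a series can be evaluated and re-expanded at any $\xi\in\bK^d$ with $v(\xi):=\min_iv(\xi_i)\ge\ep$. The \emph{initial form} of $f\ne0$ is the reduction of $\rho^{-V_\ep(f)}f(\rho^\ep X)$ modulo elements of positive valuation. It is a polynomial over the residue field, and its monomials are those at which the minimum is attained.

The substitution $X\mapsto\rho^\ep X$ identifies $\cT_\ep$ with the standard Tate algebra over $\bK$. We use the following facts from \cite[Sections 5.1, 5.2.6, and 7.3.2]{BGR}.
\begin{itemize}
\item[(T1)] We have $V_\ep(fg)=V_\ep(f)+V_\ep(g)$, and initial forms are multiplicative. A nonzero series is a unit if and only if its initial form is constant.
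\item[(T2)] The ring $\cT_\ep$ is a Noetherian unique factorization domain.
\item[(T3)] If $v(\xi)\ge\ep$, the completion of the local ring of $\cT_\ep$ at $\xi$ is $\bK[[X-\xi]]$.
\end{itemize}

\begin{lemma}\label{locglob}
Let $f,h\in\cT_\ep$ with $f\ne0$. Suppose that each irreducible factor of $f$ has a zero $\xi$, $v(\xi)\ge\ep$, such that $f$ divides $h$ in $\bK[[X-\xi]]$. Then $f$ divides $h$ in $\cT_\ep$.
\end{lemma}

\begin{proof}
Let $g$ be an irreducible factor and $\xi$ such a zero. The completion of a Noetherian local ring is faithfully flat. Hence by (T3), $f$ divides $sh$ in $\cT_\ep$ for some $s$ with $s(\xi)\ne0$. Since $g(\xi)=0$, $g$ does not divide $s$. Therefore the multiplicity of $g$ in $h$ is at least its multiplicity in $f$, and we conclude by (T2).
\end{proof}

\section{Divisors which solve an elliptic equation}\label{sec4}

Throughout this section $u$ satisfies \eqref{ass}, and the constants depend only on $d,\nu,\varrho,K,n$, and $k$ unless stated otherwise. The set $Z(u)$ has measure zero, because it lies in the union of the hypersurfaces $\{D^\gamma u=0,\ DD^\gamma u\ne0\}$, $|\gamma|<n$. The underlying measure is $d\mu=|u|\,dx$. For $x_0\in B_1$ and $r\le1$, set
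$$
U(r)=\fint_{B_r(x_0)}|u|\,dx,\qquad\Lambda(r)=\sum_{|\gamma|\le n}|D^\gamma u(x_0)|r^{|\gamma|}\ge K^{-1}r^n.
$$

\subsection{A mean oscillation estimate for the quotient}

\begin{lemma}\label{rescale}
There is $r_0\in(0,1)$ such that for $x_0\in B_1$, $r\le r_0$, and $\pi\in\cP_k$,
\begin{equation}\label{compare}
N^{-1}\Lambda(r)\le U(r)\le N\Lambda(r),\qquad\sup_{B_r(x_0)}|\pi|\le N\fint_{B_r(x_0)}|\pi|\,d\mu.
\end{equation}
In particular, $\mu(B_r(x_0))\le N\mu(B_{r/2}(x_0))$. Moreover, any sequence of functions $u(x_0+r\,\cdot)/U(r)$, in which $u$ and $x_0$ may vary and $r\to0$, has a subsequence converging in $C^2(B_1)$ to an element of $\cH_n$.
\end{lemma}

\begin{proof}
The Taylor polynomial of degree $n$ of $u(x_0+r\,\cdot)$ at the origin has norm comparable to $\Lambda(r)$. The remainder has $C^2(B_1)$ norm at most $Nr^{n+1}\le Nr\Lambda(r)$. Together with \eqref{prod}, this gives \eqref{compare} for small $r$. It also gives a subsequence converging to some $P\in\cP_n$ with $\fint_{B_1}|P|=1$. The rescaled functions $\tilde u$ satisfy
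$$
|a_{ij}(x_0+r\,\cdot)D_{ij}\tilde u|\le K(r|D\tilde u|+r^2|\tilde u|).
$$
Along a further subsequence the coefficients converge uniformly to a constant matrix, so $P\in\cH_n$.
\end{proof}

\begin{lemma}\label{osc}
There is $N_0$ such that for each $\kappa\in(0,1/2)$ there exists $\delta=\delta(\kappa)\in(0,r_0)$ with the following property. Let $x_0\in B_1$ and $r\le\delta$. Let $h\in W^1_1(B_r(x_0))$ vanish on $Z(u)$, and set $w=h/u$. Then there is $\pi\in\cP_k$ such that
$$
\sup_{B_r(x_0)}|\pi|\le N_0\fint_{B_r(x_0)}|w|\,d\mu
$$
and
\begin{equation}\label{osc-est}
\begin{split}
\fint_{B_{\kappa r}(x_0)}|w-\pi|\,d\mu&\le N_0\kappa^{k+1}\fint_{B_r(x_0)}|w|\,d\mu\\
&\quad+\frac1{\delta U(r)}\inf_{q\in\cP_m}\fint_{B_r(x_0)}\big(|h-q|+r|D(h-q)|\big)\,dx.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{polydiv} and Taylor's formula, there is $N_1$ with the following property. If $P\in\cH_n$, and $q\in\cP_m$ is zero on $Z(P)\cap B_1$ with $\fint_{B_1}|q|=1$, then the Taylor polynomial $\pi\in\cP_k$ of $q/P$ at the origin satisfies
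\begin{equation}\label{model}
\sup_{B_1}|\pi|\le N_1,\qquad\int_{B_\kappa}|q-\pi P|\le N_1\kappa^{k+1}\int_{B_\kappa}|P|\quad\text{for }\kappa\in(0,1/2).
\end{equation}
Take $N_0=2N_1$, and suppose that the assertion fails for some $\kappa$ and a sequence $\delta_j\to0$. After rescaling, we have counterexamples $u_j,h_j$ on $B_1$ with $\fint_{B_1}|u_j|=\fint_{B_1}|h_j|=1$. By Lemma \ref{rescale} we may assume that $u_j\to P\in\cH_n$ uniformly.

The choice $\pi=0$ violates \eqref{osc-est}, and for this choice the left-hand side is $\int_{B_\kappa}|h_j|/\int_{B_\kappa}|u_j|$, which is bounded. Hence the infimum in \eqref{osc-est} is $O(\delta_j)$. Along a subsequence, $h_j\to q\in\cP_m$ in $W^1_1(B_1)$.

Since $\mathbf 1_{\{u_j>0\}}\to\mathbf 1_{\{P>0\}}$ a.e., we can pass to the limit in \eqref{vanish}. Thus $q\mathbf 1_{\{P>0\}}$ has a bounded gradient and agrees a.e. in $B_1$ with a Lipschitz function. This function equals $q$ on $\{P>0\}$ and zero on $\{P<0\}$. By Lemma \ref{sign}, each zero of $P$ in $B_1$ lies in the closure of both sets. Therefore $q=0$ on $Z(P)\cap B_1$. Let $\pi$ be as in \eqref{model}. Then
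$$
\lim_{j\to\infty}\frac{\int_{B_\kappa}|h_j-\pi u_j|}{\int_{B_\kappa}|u_j|}\le N_1\kappa^{k+1},
$$
so $\pi$ satisfies both conclusions for large $j$. This is a contradiction.
\end{proof}

\subsection{Pointwise and weighted estimates}
Let $h,w$, and $H$ be as in Theorem \ref{thm-ell}. For $x_0\in B_1$ and $\pi\in\cP_k$, set
$$
G_r(x_0)=\sup_{s\ge r}\fint_{B_s(x_0)}H\,dx,\qquad|\pi|_{x_0}=\max_\gamma|D^\gamma\pi(x_0)|.
$$

\begin{proposition}\label{iter}
There are $\kappa,\bar r\in(0,1/2)$ such that for each $x_0\in B_1$ and $r=\kappa^J\bar r$, $J\ge0$, we can find $\pi\in\cP_k$ with
$$
|\pi|_{x_0}\le NG_r(x_0),\qquad\fint_{B_r(x_0)}|w-\pi|\,d\mu\le Nr^kG_r(x_0).
$$
\end{proposition}

\begin{proof}
Fix $\kappa\in(0,1/2)$ with $N_0\kappa\le1/2$, and let $\bar r\le\delta(\kappa)$ be chosen below. Put $r_j=\kappa^j\bar r$ and $G=G_r(x_0)$. All indices in this proof are at most $J$.

Starting from $\pi_0=0$, let $\pi_{j+1}-\pi_j$ be the polynomial given by Lemma \ref{osc} for $h-\pi_ju$ in $B_{r_j}(x_0)$. Set
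$$
e_j=r_j^{-k}\fint_{B_{r_j}(x_0)}|w-\pi_j|\,d\mu,\qquad\lambda_j=\frac{r_j^n}{\Lambda(r_j)}\le K.
$$
By the Poincar\'e inequality for $h$ and Taylor's formula for $\pi_ju$, the infimum in \eqref{osc-est} is at most $Nr_j^m(G+r_j|\pi_j|_{x_0})$. Hence
\begin{gather}
e_{j+1}\le\tfrac12e_j+N\lambda_j\big(G+r_j|\pi_j|_{x_0}\big),\label{rec1}\\
|D^\gamma(\pi_{j+1}-\pi_j)(x_0)|\le Nr_j^{k-|\gamma|}e_j,\quad|\gamma|\le k,\label{rec2}
\end{gather}
with $N$ independent of $\bar r$.

Since $j\kappa^j\le1$, \eqref{rec2} gives $r_j|\pi_j|_{x_0}\le N\bar r\max_{i\le j}e_i$. We fix $\bar r$ so small that \eqref{rec1} implies $e_{j+1}\le\frac34\max_{i\le j}e_i+NG$. Because $e_0\le NG$, we obtain
\begin{equation}\label{bounds}
e_j\le NG,\qquad r_j|\pi_j|_{x_0}\le NG,\qquad|D^\gamma\pi_j(x_0)|\le NG\ \text{ for }|\gamma|<k.
\end{equation}

It remains to bound the top part $\pi_j^{[k]}$. Let
$$
A(s)=\sum_{|\gamma|<n}|D^\gamma u(x_0)|s^{|\gamma|-n},
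$$
and let $j_*$ be the first index with $A(r_{j_*})\ge1/(2K)$, or $j_*=\infty$ if there is none.

\smallskip\noindent{\bf Case I}: $j<j_*$. By \eqref{ass}, $\sum_{|\gamma|=n}|D^\gamma u(x_0)|\ge1/(2K)$, and $\Lambda(r_j)\le Nr_j^n$. Thus \eqref{bounds} gives
$$
\fint_{B_{r_j}(x_0)}|h-\pi_ju|\,dx\le NGr_j^m.
$$
Let $|\gamma|=m$, and let $\zeta$ be a standard mollifier of radius $r_j$ centered at $x_0$. Integrating by parts,
$$
\Big|\int\zeta D^\gamma(\pi_ju)\Big|\le\Big|\int\zeta D^\gamma h\Big|+\int|D^\gamma\zeta|\,|h-\pi_ju|\le NG.
$$
The function $D^\gamma(\pi_ju)$ has Lipschitz constant at most $N|\pi_j|_{x_0}$. By \eqref{bounds}, it follows that $|D^\gamma(\pi_ju)(x_0)|\le NG$. On the other hand,
$$
(\pi_ju)^{[m]}=\pi_j^{[k]}u^{[n]}+\sum_{i<k}\pi_j^{[i]}u^{[m-i]}.
$$
The last sum is bounded by $NG$. By \eqref{prod}, $|\pi_j|_{x_0}\le NG$.

\smallskip\noindent{\bf Case II}: $j\ge j_*$. Since $A(\kappa s)\ge A(s)/\kappa$, we have $\lambda_j\le2K\kappa^{j-j_*}$. Then \eqref{rec1} and \eqref{bounds} give $\sum_{j\ge j_*}e_j\le NG$. Also $|\pi_{j_*}|_{x_0}\le NG$, by Case I and \eqref{rec2} if $j_*\geq1$, and trivially if $j_*=0$. Summing \eqref{rec2}, we again get $|\pi_j|_{x_0}\le NG$.

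\smallskip
The proposition follows with $\pi=\pi_J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ell}]
If $k=0$, Proposition \ref{iter} gives $\fint_{B_r(x_0)}|w|\,d\mu\le N\cM H(x_0)$. Letting $r\to0$ at Lebesgue points of $h$ outside $Z(u)$, we obtain \eqref{ptwise}.

Let $k\ge1$, and let $r=\kappa^J\bar r\le r_0/2$. Take a maximal $r/4$-separated set $\{y_i\}\subset B_1$. Take a partition of unity $\{\zeta_i\}$ on $B_1$ with $\zeta_i$ supported in $B_{r/2}(y_i)$ and $|D^\gamma\zeta_i|\le Nr^{-|\gamma|}$ for $|\gamma|\le k$. Let $\pi_i$ be the polynomial of Proposition \ref{iter} at $y_i$, and set $w_r=\sum_i\zeta_i\pi_i$. Note that $G_r(y_i)\le2^d\cM H$ in $B_r(y_i)$.

Suppose that $x\in B_1$ lies in both $B_{r/2}(y_i)$ and $B_{r/2}(y_{i'})$. Then $B_{r/2}(x)$ is contained in $B_r(y_i)$ and $B_r(y_{i'})$, and these balls are contained in $B_{2r}(x)$. By Lemma \ref{rescale},
$$
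\sup_{B_{r/2}(x)}|\pi_i-\pi_{i'}|\le N\fint_{B_{r/2}(x)}|\pi_i-\pi_{i'}|\,d\mu\le Nr^k\cM H(x).
$$
Writing $w_r=\pi_{i'}+\sum_i\zeta_i(\pi_i-\pi_{i'})$ near $x$, we conclude that
\begin{equation}\label{wr}
|D^\gamma w_r|\le N\cM H\quad\text{in }B_1,\quad|\gamma|\le k.
\end{equation}
Moreover,
$$
\int_{B_1}|w-w_r|\,d\mu\le Nr^k\sum_i\mu(B_r(y_i))G_r(y_i)\le Nr^k\int_{B_2}\cM H\,dx.
$$
Thus $w_r\to w$ a.e. along a subsequence, and in $L_1(B_1)$ by \eqref{wr}. The derivatives in \eqref{wr} are dominated by one integrable function, so they converge weakly in $L_1(B_1)$ along a further subsequence. This proves $w\in W^k_1(B_1)$ and \eqref{ptwise}.

Finally, $\cM$ is bounded on $L_\infty$ and on $L_p(\omega\,dx)$ for $\omega\in A_p$ \cite{Muck}, and these spaces consist of locally integrable functions. Hence \eqref{weighted} follows from \eqref{ptwise}.
\end{proof}

\section{General smooth divisors}\label{sec5}

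In this section functions are complex-valued, and we use the conventions of Section \ref{sec-tate}. Fix $x_*\in\Omega$ at which $u$ has finite order $n$. A \emph{center} is a sequence $x=(x_j)$ with limit $x_*$.

\subsection{Factors of the Taylor series}
Let $h=(h_j)$ be a sequence of smooth functions on a fixed neighborhood of $x_*$. Suppose that for each $\gamma$, $|D^\gamma h_j|\le N_\gamma$ there for almost all $j$. Given a scale $\rho$ and a center $x$, define
$$
\hat h=\sum_\gamma\big[D^\gamma h_j(x_j)/\gamma!\big]X^\gamma\in\bK_\rho[[X]].
$$
Its coefficients have nonnegative valuation, so $\hat h\in\cT_\ep$ and $V_\ep(\hat h)\ge0$ for all $\ep>0$. The constant sequence $u$ gives a series $\hat u=\sum u_\gamma X^\gamma$.

A \emph{real point} is an element $\xi\in\bK^d$ with $v(\xi)>0$ which is represented by a sequence $\xi_j\in\bR^d$. At such a point, Taylor's formula of arbitrarily high order gives
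\begin{equation}\label{eval}
(D^\gamma\hat h)(\xi)=\big[D^\gamma h_j(x_j+\xi_j)\big].
\end{equation}
Thus the expansion of $\hat h$ at $\xi$ is the series attached to the center $x+\xi$.

Let $\ell$ be the least $|\gamma|$ with $v(u_\gamma)=0$. Then $\ell\le n$. Choose $\delta\in(0,1]$, depending on $\rho$ and $x$, such that $v(u_\gamma)>n\delta$ for $|\gamma|<\ell$.

\begin{lemma}\label{newton}
Let $0<\ep<\delta$. Then $V_\ep(\hat u)=\ell\ep$, and the initial form of $\hat u$ is homogeneous of degree $\ell$. Each irreducible factor $g$ of $\hat u$ in $\cT_\ep$ has a homogeneous initial form of some degree $\ell(g)\ge1$, and
\begin{equation}\label{small}
v(g(0))\ge V_\ep(g)+\delta-\ep.
\end{equation}
\end{lemma}

\begin{proof}
For $0<s\le\delta$ and $|\gamma|\ne\ell$ we have $v(u_\gamma)+s|\gamma|>\ell s$. Hence $V_s(\hat u)=\ell s$, and the minimum is attained only in degree $\ell$. Factors of a homogeneous polynomial are homogeneous, so by (T1) the initial form of $g$ is homogeneous and nonconstant.

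Write $\hat u=fg$. The functions $s\mapsto V_s(f)$ and $s\mapsto V_s(g)$ are concave on $[\ep,\delta]$, and their sum is $\ell s$. Both are therefore affine there. The right derivative of $V_s(g)$ at $s=\ep$ is $\ell(g)$. Thus
$$
v(g(0))\ge V_\delta(g)=V_\ep(g)+\ell(g)(\delta-\ep).\qedhere
$$
\end{proof}

\begin{definition}
We say that $u$ has \emph{property} (R) at $x_*$ if for every scale, every center, and all sufficiently small $\ep>0$, each irreducible factor of $\hat u$ in $\cT_\ep$ vanishes at a real point $\xi$ with $v(\xi)\ge\ep$.
\end{definition}

\begin{lemma}\label{realzero}
Condition \textup{(iv)} of Theorem \ref{thm0} implies property \textup{(R)} at every $x_*\in\Omega$.
\end{lemma}

\begin{proof}
Let $m$ be the integer in (iv) for a closed ball centered at $x_*$, and let $0<\ep<\delta/(m+1)^2$. Suppose that $\hat u=fg$ in $\cT_\ep$, where $g$ is irreducible and has no zero at real points with $v(\xi)\ge\ep$. Multiplying $g$ by a power of $\rho$, we may assume that $V_\ep(g)=0$. Then $V_\ep(f)\ge0$.

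We first represent $f$ and $g$ by functions. Since $v(g_\gamma)\ge-\ep|\gamma|$, we can choose representatives of the coefficients with $|g_{\gamma,j}|\le\rho_j^{-\ep(|\gamma|+1)}$ for all $j$. The function $g_j(X)=\sum_\gamma g_{\gamma,j}X^\gamma$ is holomorphic and bounded by $2^d\rho_j^{-\ep}$ on the polydisc of radius $\rho_j^\ep/2$. Let $\Gamma_j\subset\bR^d$ be the closed ball of radius $\rho_j^{2\ep}$ about the origin. By Cauchy's estimates,
\begin{equation}\label{cauchy}
|D^\gamma g_j|\le N_\gamma\rho_j^{-\ep(|\gamma|+1)}\quad\text{on }\Gamma_j.
\end{equation}
Hence on $\Gamma_j$ the derivative of order $\gamma$ of the Taylor remainder of $g_j$ beyond degree $L\ge|\gamma|$ is $O(\rho_j^{\ep(L-2|\gamma|)})$. Letting $L\to\infty$, we get
\begin{equation}\label{eval2}
(D^\gamma g)(\xi)=[D^\gamma g_j(\xi_j)]\quad\text{whenever }\xi_j\in\Gamma_j.
\end{equation}
We define $f_j$ in the same way. It also satisfies \eqref{cauchy} and \eqref{eval2}.

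Apply \eqref{eval2} at a minimum point of $|g_j|$ on $\Gamma_j$. Since $g$ has no real zero, there is a constant $C$ with $|g_j|\ge\rho_j^C$ on $\Gamma_j$.

Next, put $R_j=u(x_j+\cdot)-f_jg_j$. Apply \eqref{eval} and \eqref{eval2} at a maximum point of $|D^\gamma R_j|$ on $\Gamma_j$. Since $\hat u=fg$, the sequence $\sup_{\Gamma_j}|D^\gamma R_j|$ is negligible for each $\gamma$. By \eqref{cauchy} and the lower bound for $g_j$, so is $\|R_j/g_j\|_{C^m(\Gamma_j)}$.

We now have the exact factorization
$$
u(x_j+\cdot)=(f_j+R_j/g_j)\,g_j\quad\text{on }\Gamma_j.
$$
By \eqref{cauchy}, it satisfies \eqref{factor} with $r=\rho_j^{(m+2)\ep}$ for almost all $j$. Condition (iv) gives $|g_j(0)|\ge\rho_j^{m(m+2)\ep}$, that is, $v(g(0))\le m(m+2)\ep$. Comparing with \eqref{small}, we get $\delta\le(m+1)^2\ep$. This contradicts the choice of $\ep$.
\end{proof}

\subsection{The a priori estimate}

\begin{proposition}\label{key}
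Suppose that $u$ has finite order $n$ and property \textup{(R)} at $x_*$. Let $w_j$ be smooth functions such that $h_j=uw_j$ satisfies $\|h_j\|_{C^j}\le1$ on a fixed neighborhood of $x_*$. Then $\lim_j|D^\gamma w_j(x_j)|<\infty$ for every center $x$ and every $\gamma$.
\end{proposition}

\begin{proof}
For a scale $\rho$ and a center $x$, let $\ord(\rho,x)\le n$ be the least $|\gamma|$ for which $D^\gamma u(x_j)$ is not $\rho$-negligible. We say that $w$ is \emph{moderate at} $(\rho,x)$ if all the sequences $D^\gamma w_j(x_j)$ are $\rho$-moderate. In that case they define a series $\hat w\in\bK_\rho[[X]]$, and $\hat h=\hat u\hat w$. We prove the following statement by induction on $l$:
\begin{equation}\tag{$C_l$}
\text{for all $\rho$ and $x$ with $\ord(\rho,x)\le l$, $w$ is moderate at $(\rho,x)$.}
\end{equation}
This suffices. Indeed, if $b_j=|D^\gamma w_j(x_j)|\to\infty$, then $(b_j)$ is not moderate for the scale $\rho_j=1/\log b_j$, which contradicts $(C_n)$.

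\smallskip\noindent{\bf Step 1.} \emph{Let $\ord(\rho,x)=l$, and suppose that $F_l(x_j)D^\gamma w_j(x_j)$ is bounded for each $\gamma$. Then $w$ is moderate at $(\rho,x)$.}

Taking homogeneous Taylor parts at $x_j$ in $h_j=uw_j$, we have
$$
u^{[l]}w_j^{[i]}=h_j^{[i+l]}-\sum_{s<l}u^{[s]}w_j^{[i+l-s]}-\sum_{l<s\le i+l}u^{[s]}w_j^{[i+l-s]}.
$$
The first two terms on the right are bounded. The last term involves only parts of $w_j$ of degree less than $i$. Also, $\|u^{[l]}\|\ge\rho_j^C$ for some $C$. By \eqref{prod} and induction on $i$, every $w_j^{[i]}$ is moderate.

Step 1 applies in particular when $F_l(x_j)=0$ for almost all $j$. With $F_0=0$, this proves $(C_0)$. From now on, let $l\ge1$ and assume $(C_{l-1})$.

\smallskip\noindent{\bf Step 2.} \emph{Let $\ord(\rho,x)=l$ and $\sigma_j:=F_l(x_j)>0$. Then $\sigma$ is a $\rho$-negligible scale. Form $\hat u$ and $\hat h$ over $\bK_\sigma$ with center $x$, and suppose that $\hat u$ divides $\hat h$ in $\bK_\sigma[[X-\xi]]$ at every real point $\xi$. Then $w$ is moderate at $(\rho,x)$.}

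By the definition of $\sigma$, $\ord(\sigma,x)<l$. Hence by $(C_{l-1})$, $\hat w\in\bK_\sigma[[X]]$ is defined and $\hat h=\hat u\hat w$. By property (R) and Lemma \ref{locglob}, $\hat u$ divides $\hat h$ in $\cT_\ep$ for all small $\ep$. Since $\bK_\sigma[[X]]$ is a domain, the quotient is $\hat w$. Its size is now given by (T1) and Lemma \ref{newton}:
$$
V_\ep(\hat w)=V_\ep(\hat h)-V_\ep(\hat u)\ge-n\ep.
$$
Letting $\ep\to0$, we find that $v_\sigma(D^\gamma w_j(x_j))\ge0$ for every $\gamma$. Thus $\sigma_jD^\gamma w_j(x_j)\to0$, and Step 1 applies.

\smallskip\noindent{\bf Step 3.} \emph{If $\ord(\rho,x)\le l$, then $\hat u$ divides $\hat h$ in $\bK_\rho[[X]]$.}

By $(C_{l-1})$ and Step 1, we may assume that $\ord(\rho,x)=l$ and $F_l(x_j)>0$. Write $F_l(x_j)=\rho_j^{A_j}$, so that $A_j\to\infty$, and put $\eta_j=A_j^{-1/2}$.

We move the center by a standard point selection argument (cf. \cite{HV}). For fixed $j$, start from $y^0=x_j$. As long as possible, choose $y^{i+1}$ with
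$$
|y^{i+1}-y^i|\le F_l(y^i)^{\eta_j},\qquad F_l(y^{i+1})<\tfrac12F_l(y^i).
$$
Let $y_j$ be the last point, or the limit if the process does not stop. Then
$$
|y_j-x_j|\le\frac{F_l(x_j)^{\eta_j}}{1-2^{-\eta_j}}\le2A_j^{1/2}\rho_j^{A_j^{1/2}},
$$
which is $\rho$-negligible. Consequently the centers $x$ and $y$ give the same series $\hat u$ and $\hat h$ over $\bK_\rho$, and $\ord(\rho,y)=l$. It is enough to show that $w$ is moderate at $(\rho,y)$.

If $F_l(y_j)=0$ for almost all $j$, this follows from Step 1. Otherwise put $\sigma_j=F_l(y_j)>0$. The process has stopped at $y_j$, so
$$
F_l(y_j+\xi_j)\ge\sigma_j/2\quad\text{whenever }|\xi_j|\le\sigma_j^{\eta_j}.
$$
Since $\eta_j\to0$, this holds for every real point $\xi$ over $\bK_\sigma$. Hence $\ord(\sigma,y+\xi)<l$. By $(C_{l-1})$ and \eqref{eval}, the hypothesis of Step 2 holds for the center $y$. Thus $w$ is moderate at $(\rho,y)$.

\smallskip\noindent{\bf Step 4.} \emph{The statement $(C_l)$ holds.}

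Again we may assume that $\ord(\rho,x)=l$ and $\sigma_j=F_l(x_j)>0$. For some $\gamma$ with $|\gamma|=l$ and some $C$, we have $|D^\gamma u(x_j)|\ge\rho_j^C$. As $\sigma$ is $\rho$-negligible, this gives $v_\sigma(D^\gamma u(x_j))=0$. For a real point $\xi$ over $\bK_\sigma$,
$$
D^\gamma u(x_j+\xi_j)-D^\gamma u(x_j)=O(|\xi_j|),\qquad v_\sigma(\xi)>0.
$$
Therefore $\ord(\sigma,x+\xi)\le l$. By Step 3, applied to the scale $\sigma$ and the centers $x+\xi$, the hypothesis of Step 2 holds. Hence $w$ is moderate at $(\rho,x)$, and the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-gen}]
By Lemma \ref{realzero}, $u$ has property (R) at every point. Suppose that \eqref{apriori} fails for all $m$ and $N$. Then there are $w_j\in C^\infty(\Omega)$, $x_j\in E$, and a multi-index $\gamma$ with $|\gamma|\le k$ such that
$$
\|uw_j\|_{C^j(E')}\le1,\qquad|D^\gamma w_j(x_j)|\ge j
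$$
for almost all $j$. This contradicts Proposition \ref{key} at $x_*=\lim_jx_j\in E$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm0} and the corollaries}

\begin{proof}[Proof of Theorem \ref{thm0}]
Assume (iv), so that \eqref{apriori} holds. If $uw_j$ converges in $C^\infty(\Omega)$, then $w_j$ is a Cauchy sequence by \eqref{apriori}. Since the zeros have finite order, $Z(u)$ has empty interior. This proves (iii).

To prove (i), use a partition of unity to write $S=\sum_iS_i$ with compactly supported $S_i$. Choose compact neighborhoods $E_i$ of $\operatorname{supp}S_i$ and $E_i'$ of $E_i$ such that the family $\{E_i'\}$ is locally finite in $\Omega$. For suitable $k_i$ and $m_i$, \eqref{apriori} gives
$$
|\langle S_i,w\rangle|\le N_i\|w\|_{C^{k_i}(E_i)}\le N_i'\|uw\|_{C^{m_i}(E_i')},\quad w\in C^\infty(\Omega).
$$
By the Hahn--Banach theorem, there is a distribution $T_i$ of order at most $m_i$, supported in $E_i'$, with $\langle T_i,uw\rangle=\langle S_i,w\rangle$. Then $T=\sum_iT_i$ solves $uT=S$. Clearly (i) implies (ii).

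Now assume (ii) or (iii). Let $E\subset\Omega$ be compact, and let $E'\subset\Omega$ be a compact neighborhood of $E$. We claim that for some $m_0$ and $N$,
\begin{equation}\label{zero}
\sup|w|\le N\|uw\|_{C^{m_0}(\Omega)}\quad\text{for all smooth $w$ supported in }E'.
\end{equation}
Otherwise there are $w_j$ supported in $E'$ with $\sup|w_j|\ge j$ and $\|uw_j\|_{C^j(\Omega)}\le1/j$ for every $j$. Under (iii), multiplication by $u$ is injective with closed range, so $w_j\to0$ by the open mapping theorem. Under (ii), for each $S\in L_1(\Omega)$ the sequence $\int Sw_j=\langle T,uw_j\rangle$ tends to zero, so $w_j$ is bounded in $L_\infty$ by the uniform boundedness principle. Either case is a contradiction, and \eqref{zero} follows.

Let $x\in E$, and let $\chi_r=\chi((\cdot-x)/r)$, where $\chi\in C_0^\infty(B_1)$ and $\chi(0)=1$. Taking $w=\chi_r$ in \eqref{zero} and letting $r\to0$, we see that $u$ has order at most $m_0$ at $x$. If \eqref{factor} holds with $m\ge m_0$ so large that $B_{1/m}(x)\subset E'$ for all $x\in E$, we take $w=\chi_r/g$ and obtain
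$$
|g(x)|^{-1}\le N\|\chi_rf\|_{C^{m_0}(B)}\le N'r^{-m_0-1}.
$$
If also $m\ge\max\{m_0+2,N'\}$, this gives $|g(x)|\ge r^m$ for $r<1/m$. Thus (iv) holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
The proof of \eqref{apriori} used only property (R) and the finite order of the zeros, and \eqref{apriori} implies (i). So it suffices to verify (R). Fix a scale and a center. If $\ell=0$, then $\hat u$ is a unit, so we assume that $\ell\ge1$. By (T1), the degrees $\ell(g)$ of the irreducible factors, counted with multiplicity, add up to $\ell$.

(a) We have $v(F_\ell(x_j))>0$. The \L ojasiewicz inequality for $F_\ell$ gives a real point $\xi$ with $F_\ell(x_j+\xi_j)=0$. By \eqref{eval}, $\hat u$ vanishes at $\xi$ to order at least $\ell$. Let $\ep<\min\{\delta,v(\xi)\}$, and let $g$ be an irreducible factor. If $X^\gamma$ occurs in the initial form of $g$, then $D^\gamma g$ has a constant initial form and is a unit. Thus $g$ vanishes at $\xi$ to order at most $\ell(g)$. The orders add up to at least $\ell$, so each factor vanishes at $\xi$ to order exactly $\ell(g)\ge1$.

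(b) We have $v(u(x_j))>0$, so by \eqref{Loj} there is a real point $\xi$ with $\hat u(\xi)=0$. Let $\ep<\min\{\delta,v(\xi)\}$. If $\hat u$ is irreducible, we are done. Otherwise $\ell=2$ and $\hat u=g_1g_2$, where $\ell(g_1)=\ell(g_2)=1$ and $g_1(\xi)=0$.

Since $u$ is real, the conjugate $\bar g_2$ is a unit multiple of $g_1$ or of $g_2$. In the first case $g_2(\xi)=0$. In the second case, choose $i$ such that $X_i$ occurs in the initial form of $g_2$. By the Weierstrass preparation theorem \cite[Section 5.2.2]{BGR}, the restriction of $g_2$ to the $X_i$-axis has exactly one zero of valuation at least $\ep$. Its conjugate is also a zero, so this zero is a real point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
By Aronszajn's theorem \cite{Aro}, $u$ has no zero of infinite order. Thus, after a translation and a dilation, \eqref{ass} holds near each point for every $k$, with $K$ depending on $k$. If $h$ is smooth and zero on $Z(u)$, we apply \eqref{weighted} with $p=\infty$ to its real and imaginary parts for all $k$. It follows that $h/u$ extends to a smooth function. In particular, the ideal is closed and Theorem \ref{thm0} applies.

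If the zeros have order at most $n$, then \eqref{weighted} and a covering argument give \eqref{apriori} with $m=k+n$. The last assertion follows from the Hahn--Banach argument above.
\end{proof}

\begin{remark}
Theorem \ref{thm-gen} is proved by contradiction and gives no bound for $m$ in terms of $k$. We have determined the optimal loss only for the divisors in Theorem \ref{thm-ell}. Ideals with several generators are not treated here.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Aro} N. Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. (9) 36 (1957), 235--249.

\bibitem{BM} E. Bierstone and P. D. Milman, \emph{Resolution of singularities in Denjoy--Carleman classes}, Selecta Math. (N.S.) 10 (2004), 1--28.

\bibitem{BFJ} J. Bonet, L. Frerick, and E. Jord\'a, \emph{The division problem for tempered distributions of one variable}, J. Funct. Anal. 262 (2012), 2349--2358.

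\bibitem{BGR} S. Bosch, U. G\"untzer, and R. Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.

\bibitem{BC} M. Brelot and G. Choquet, \emph{Polyn\^omes harmoniques et polyharmoniques}, Second colloque sur les \'equations aux d\'eriv\'ees partielles (Bruxelles, 1954), 45--66.

\bibitem{CC} J. Chaumat and A.-M. Chollet, \emph{Division par un polyn\^ome hyperbolique}, Canad. J. Math. 56 (2004), 1121--1144.

\bibitem{DP} H. Dong and T. Phan, \emph{Weighted mixed-norm $L_p$ estimates for equations in non-divergence form with singular coefficients: the Dirichlet problem}, arXiv preprint, 2021.

\bibitem{Fio} G. Fioravanti, \emph{A priori regularity estimates for ratio of solutions to elliptic equations with a product structure of two-dimensional nodal sets}, arXiv:2605.23666.

\bibitem{HV} H. Hofer and C. Viterbo, \emph{The Weinstein conjecture in the presence of holomorphic spheres}, Comm. Pure Appl. Math. 45 (1992), 583--622.

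\bibitem{Hor} L. H\"ormander, \emph{On the division of distributions by polynomials}, Ark. Mat. 3 (1958), 555--568.

\bibitem{LL} F. Lin and Z. Lin, \emph{Boundary Harnack principle on nodal domains}, arXiv:2106.08524.

\bibitem{LM1} A. Logunov and E. Malinnikova, \emph{On ratios of harmonic functions}, Adv. Math. 274 (2015), 241--262.

\bibitem{LM2} A. Logunov and E. Malinnikova, \emph{Ratios of harmonic functions with the same zero set}, Geom. Funct. Anal. 26 (2016), 909--925.

\bibitem{Loj} S. \L ojasiewicz, \emph{Sur le probl\`eme de la division}, Studia Math. 18 (1959), 87--136.

\bibitem{Mal} B. Malgrange, \emph{Ideals of differentiable functions}, Oxford University Press, 1966.

\bibitem{Mal03} B. Malgrange, \emph{Id\'eaux de fonctions diff\'erentiables et division des distributions}, Journ\'ees math\'ematiques X-UPS (2003), 1--25.

\bibitem{Muck} B. Muckenhoupt, \emph{Weighted norm inequalities for the Hardy maximal function}, Trans. Amer. Math. Soc. 165 (1972), 207--226.

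\bibitem{Mur} B. H. Murdoch, \emph{A theorem on harmonic functions}, J. London Math. Soc. 39 (1964), 581--588.

\bibitem{Rob} A. Robinson, \emph{Function theory on some nonarchimedean fields}, Amer. Math. Monthly 80 (1973), 87--109.

\bibitem{Sch} L. Schwartz, \emph{Th\'eorie des distributions}, Hermann, 1950--1951.

\bibitem{TTV1} S. Terracini, G. Tortone, and S. Vita, \emph{A priori H\"older estimates for equations degenerating on nodal sets}, arXiv:2507.18991.

\bibitem{TTV2} S. Terracini, G. Tortone, and S. Vita, \emph{A priori regularity estimates for equations degenerating on nodal sets}, arXiv:2404.06980.

\bibitem{Tou} J.-C. Tougeron, \emph{Id\'eaux de fonctions diff\'erentiables}, Springer, 1972.

\bibitem{Vit} S. Vita, \emph{Schauder estimates for ratios of elliptic solutions under zero set inclusion}, arXiv:2610.28077.

\bibitem{Whi} H. Whitney, \emph{On ideals of differentiable functions}, Amer. J. Math. 70 (1948), 635--658.

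\end{thebibliography}

\end{document}
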